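\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage{hyperref}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Pol{\mathcal{P}}
\def\Q{\mathcal{Q}}
\def\Sh{\mathcal{S}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}
\def\fin{\mathrm{fin}}
\def\one{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\en}{\mathcal{E}}

\begin{document}
\title{Rigidity and Tolerance in invariant point processes: Riesz gases and the classification of conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

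\begin{abstract}
A function is conserved by a point process on $\R^d$ if its sum over the points in any bounded open set is determined by the points outside that set. Ghosh and Peres found that the Ginibre ensemble conserves the constants and that the planar Gaussian zeroes conserve the affine functions. We show that these are the first two levels of a hierarchy which occurs in thermal equilibrium. In every dimension and at every temperature, each thermodynamic limit of the periodic Riesz gas with exponent $s\le0$ conserves the polynomials of degree at most $-s/2$. Subject to these constraints, the conditional law of the inside points is equivalent to Lebesgue measure. Both statements follow from a general principle for long range gases: the outside determines the inside exactly up to changes of finite energy. We then find all possible spaces of conserved functions for isometry invariant processes in dimension $d\ge2$. Unless the outside determines the inside completely, the space is one of an explicit list of polynomial spaces, indexed by partitions into distinct parts. Every space on the list is realized, with no further constraint, by a mixing process. In particular, for every $k$ there is an invariant planar process in which the outside determines the first $k$ complex moments and nothing more.
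\end{abstract}

\section{Introduction}
\label{intro}

Let $X$ be a simple point process on $\R^d$. We identify it with its counting measure and write $X(\ph)=\sum_{x\in X}\ph(x)$. A bounded open set $D$ splits $X$ into $X_\inn=X\cap D$ and $X_\out=X\setminus D$.

Ghosh and Peres \cite{GP} asked how much of $X_\inn$ is determined by $X_\out$ when $X$ is translation invariant, and answered the question for two planar processes. For the Ginibre ensemble the answer is the number of points. For the zeroes of the planar Gaussian analytic function (GAF) it is the number and the sum of the points. They called these conservation laws \emph{rigidity}, and the absence of any further constraint \emph{tolerance}. They also asked for processes in which exactly the first $k$ moments are determined, for $k\ge3$. Such processes were found in \cite{GK,GGT}, but they are not translation invariant.

This leaves two questions about invariant processes. Which conservation laws hold for interacting particles in thermal equilibrium? And which conservation laws are possible at all? We answer the first for a general class of long range interactions, and the second for all isometry invariant processes in dimension $d\ge2$.

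\begin{definition}
A continuous function $\ph:\R^d\to\R$ is \textbf{conserved} by $X$ if, for every bounded open $D$, the sum $X_\inn(\ph)$ is a.s.\ equal to a measurable function of $X_\out$. The space of conserved functions is denoted by $V(X)$. The process is \textbf{maximally rigid} if $X_\inn$ itself is a.s.\ a measurable function of $X_\out$ for every such $D$.
\end{definition}

Let $\pi_D$ be the law of the unit Poisson process on $D$. For a finite dimensional space $V$ of polynomials and a finite configuration $\xi$, let $M_V(\xi)=(\xi(\ph))_{\ph\in V}$. Let $\kappa_V(\xi,\cdot)$ be the regular conditional distribution of $\pi_D$ given that $M_V$ equals $M_V(\xi)$. If $1\in V$ and $\xi$ has $n$ points, then by the coarea formula $\kappa_V(\xi,\cdot)$ is, for a.e.\ $\xi$, equivalent to the surface measure on
\[
\Big\{\zeta\in D^n:\ \sum_{i=1}^n\ph(\zeta_i)=\xi(\ph)\text{ for all }\ph\in V\Big\}.
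\]

\begin{definition}
The process $X$ is \textbf{of type $V$} if $V\subset V(X)$ and, for every bounded open $D$, the law of $X_\inn$ is absolutely continuous with respect to $\pi_D$, and a.s.\ the conditional law of $X_\inn$ given $X_\out$ is mutually absolutely continuous with $\kappa_V(X_\inn,\cdot)$.
\end{definition}

Thus the outside of a process of type $V$ determines the $V$-moments of the inside and nothing more. Write $\Pol_p$ for the real polynomials of degree at most $p$. The theorems of \cite{GP} say that the Ginibre ensemble has type $\Pol_0$ and that the GAF zeroes have type $\Pol_1$.

The periodic \emph{Riesz gas} with exponent $s<d$ and inverse temperature $\beta>0$ consists of $N$ points on the cubic torus $\T_N$ of volume $N$, with joint density proportional to
\[
\exp\Big(-\beta\sum_{i<j}v_N(x_i-x_j)\Big),\qquad v_N(x)=\frac1N\sum_{k\ne0}|k|^{s-d}e^{ik\cdot x},
\]
where $k$ runs over the dual lattice; see the survey \cite{Lew}. For $s\le0$ put $p=\lfloor-s/2\rfloor$. Up to a positive factor, $v_N$ is the periodic version of $(-1)^{p+1}|x|^{-s}$, or of $(-1)^{p+1}|x|^{2p}\log|x|$ when $s=-2p$. In particular $s=0$ is the logarithmic gas, and the Ginibre ensemble is a planar logarithmic gas at one special temperature. A \emph{thermodynamic limit} is any limit point in law, as $N\to\infty$, of the periodically extended configurations. Such limits exist and are translation invariant.

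We prove that the gas acquires a new level of rigidity each time $-s$ reaches an even integer.

\begin{theorem}
\label{riesz-1}
Let $d\ge1$, $\beta>0$ and $s\le0$. In every thermodynamic limit of the Riesz gas, the outside determines all moments of the inside of degree at most $-s/2$.
\end{theorem}

\begin{theorem}
\label{riesz-2}
Every such limit is of type $\Pol_{\lfloor-s/2\rfloor}$. In particular, no polynomial of higher degree is conserved.
\end{theorem}

For instance, the logarithmic gas has the type of the Ginibre ensemble in every dimension and at every temperature. The planar gas with interaction $|x|^2\log|x|$ has the type of the GAF zeroes.

Neither homogeneity nor isotropy is needed. Suppose that the long range part of the interaction has Fourier transform $w\ge0$. The \emph{energy} of a signed measure $\mu$ is $\en(\mu)=(2\pi)^{-d}\int w|\hat\mu|^2$. Let $V_w$ be the space of continuous functions annihilated by all finitely supported signed measures of finite energy.

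\begin{theorem}
\label{principle}
For any interaction satisfying conditions \textup{(A1)--(A3)} of Section \ref{gases} and any $\beta>0$, every thermodynamic limit is of type $V_w$.
\end{theorem}

Two finite configurations have the same $V_w$-moments exactly when their difference has finite energy (Lemma \ref{Vw}). So the theorem says that the outside forbids the changes of infinite energy and allows the others.

We turn to the second question. Let $\ell=(\ell_0>\ell_1>\dots>\ell_{r-1}>0)$ be a partition into distinct parts, possibly empty, and set
\[
V_\ell=\operatorname{span}\big\{|x|^{2j}h(x):\ 0\le j<r,\ h\text{ a harmonic polynomial of degree less than }\ell_j\big\}.
\]
The next theorem needs no moment, mixing or regularity assumption.

\begin{theorem}
\label{class}
Let $d\ge2$ and let $X$ be a point process on $\R^d$ whose law is invariant under isometries. Then either $X$ is maximally rigid, or $V(X)=V_\ell$ for a unique $\ell$.
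\end{theorem}

The first alternative occurs for a randomly moved lattice. All the others occur as well.

\begin{theorem}
\label{realize}
For every $d\ge2$ and every $\ell$ there is an isometry invariant, mixing point process on $\R^d$ of finite intensity which is of type $V_\ell$ and has $V(X)=V_\ell$.
\end{theorem}

The Poisson process, the Ginibre ensemble and the GAF zeroes correspond to $\ell=\emptyset$, $(1)$ and $(2)$. The space $\Pol_p$ corresponds to $(p+1,p-1,\dots)$. In the plane, $\ell=(k)$ gives the complex moments $\sum z^j$ with $0\le j<k$. Theorem \ref{realize} therefore answers the question of \cite{GP} within the class of invariant processes. The processes that prove it are built for the purpose and are not physical models. For the gases, on the other hand, we do not prove uniqueness or mixing of the limit.

Several cases at the bottom level of Theorems \ref{riesz-1} and \ref{riesz-2} are known. Number rigidity of the one dimensional Coulomb gas ($s=-1$) goes back to Aizenman and Martin \cite{AM}. For $d=1$ and $s=0$, number rigidity was proved by Chhaibi and Najnudel \cite{CN} and by Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM}. The latter paper also proves the canonical DLR equations, which give tolerance, and shows in any dimension that such equations force number rigidity for suitable unbounded potentials. Lebl\'e \cite{Le} proved the DLR equations and number rigidity for the confined planar Coulomb gas, and Pei \cite{Pei} proved the DLR equations for $d=1$ and $-1<s<0$. For $s>0$, non-rigid limits were obtained by Dereudre and Vasseur \cite{DV} when $d-1<s<d$, and by Thoma \cite{Th} when $s=d-2$. For $s\le-2$ our results show that the usual canonical DLR equations fail, since no point can be moved on its own.

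For higher moments, Lachi\`eze-Rey \cite{LR} gave spectral criteria for rigidity through linear statistics, together with stationary examples built from lattices. Isotropic processes with arbitrarily high orders of hyperuniformity were constructed by Lotz and Klatt \cite{LK} and by Bj\"orklund \cite{Bj}, whose examples are maximally rigid. As far as we know, no translation invariant process had been shown to have an exact finite type beyond that of the GAF zeroes. Note also that for an isotropic process the spectral criteria depend only on the degree of the moment. They lead to the spaces $\Pol_p$ and do not detect the rest of the list in Theorem \ref{class}.

\section{Plan of the paper}

Section \ref{setup} contains general criteria for rigidity and tolerance and describes the gases. Section \ref{outline} explains the strategy. In Section \ref{estimates} we obtain estimates for the finite gases. We use them to prove the rigidity half of Theorem \ref{principle} in Section \ref{rigidity} and the tolerance half in Section \ref{tolerance}. Theorems \ref{class} and \ref{realize} are proved in Sections \ref{classification} and \ref{construction}, which rely only on Section \ref{genset}. A lower bound for the partition function, used in Section \ref{estimates}, is deferred to Section \ref{deferred}.

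\section{Models and Setup}
\label{setup}

\subsection{The general setup}
\label{genset}

We write $B_R$ for the open ball of radius $R$ about the origin, $\|\mu\|$ for the total variation of $\mu$, and $\hat\mu(k)=\mu(e^{-ik\cdot x})$. Measures are called equivalent if they are mutually absolutely continuous.

Given $D$, we resample the inside of $X$ in two ways. The process $X'$ agrees with $X$ outside $D$, and $X'_\inn$ is a conditionally independent copy of $X_\inn$ given $X_\out$. Thus $X'$ has the law of $X$. A function of $X_\inn$ is determined by $X_\out$ if and only if it a.s.\ takes the same value on $X_\inn$ and on $X'_\inn$. The process $X^*$ also agrees with $X$ outside $D$, but $X^*_\inn$ is drawn from $\kappa_V(X_\inn,\cdot)$.

\begin{lemma}
\label{criterion}
Suppose that $V\subset V(X)$ and that, for every $D$, the law of $X_\inn$ is absolutely continuous with respect to $\pi_D$ and the laws of $X$ and $X^*$ are equivalent. Then $X$ is of type $V$.
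\end{lemma}

\begin{proof}
Equivalent laws have a.s.\ equivalent conditional laws given the outside and the $V$-moments of the inside. For $X^*$ this conditional law is $\kappa_V$. For $X$ it is the conditional law given $X_\out$ alone, because the moments are functions of $X_\out$.
\end{proof}

\begin{lemma}
\label{density}
\textup{(i)} Let $1,\ph_1,\dots,\ph_K$ be linearly independent polynomials and $\ph=(\ph_1,\dots,\ph_K)$. For $n\ge K$ independent uniform points $x_i$ in $D$, the vector $\sum_i\ph(x_i)$ has a density on $\R^K$.

\textup{(ii)} If $X$ is translation invariant with positive intensity and is of type $V$, where $1\in V$, then no polynomial outside $V$ is conserved.
\end{lemma}

\begin{proof}
(i) The vectors $\partial_a\ph(x)$ span $\R^K$, since otherwise a nontrivial combination of the $\ph_i$ would be constant. So some $K\times K$ minor of the differential of $(x_i)\mapsto\sum\ph(x_i)$ is a nonzero polynomial, and this map is a submersion almost everywhere.

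(ii) Let $\psi\notin V$ be a polynomial. By (i), for a.e.\ $\xi$ with at least $\dim V$ points, the sum of $\psi$ has a non-atomic law under $\kappa_V(\xi,\cdot)$. For large $D$ the configuration $X_\inn$ has that many points with positive probability.
\end{proof}

\subsection{The gases}
\label{gases}

Let $\T_N=(\R/L\Z)^d$ with $L^d=N$, and let $\Lambda_N=(2\pi/L)\Z^d\setminus\{0\}$. For real compactly supported distributions, or measures on the torus, put
\[
\ip\mu\nu_N=\frac1N\sum_{k\in\Lambda_N}w(k)\hat\mu(k)\overline{\hat\nu(k)},\qquad
\ip\mu\nu=\frac1{(2\pi)^d}\int w\,\hat\mu\,\overline{\hat\nu},
\]
and write $\en_N(\mu)=\ip\mu\mu_N$ and $\en(\mu)=\ip\mu\mu$. The Hamiltonian of $X=\{x_1,\dots,x_N\}\subset\T_N$ is
\[
H(X)=\tfrac12\en_N(X)+\sum_{i<j}\sum_{n\in\Z^d}u(x_i-x_j+Ln).
\]
We call the second term the short range energy. Our assumptions are as follows.
\begin{itemize}
\item[(A1)] The function $w:\R^d\setminus\{0\}\to[0,\infty)$ is even and continuous, $w(k)\to\infty$ as $k\to0$, and $\int w=\infty$. For some integer $m\ge2$ we have $w(k)\le C|k|^{1-m}e^{-|k|}$.
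\item[(A2)] $\en_N(\nu)\to\en(\nu)$ for every finitely supported distribution $\nu$ of finite energy.
\item[(A3)] The function $u\ge0$ is even and measurable, and $\sup_{|x|\ge\delta}|x|^{d+1}u(x)<\infty$ for all $\delta>0$.
\end{itemize}
Let $U_N$ be the law of $N$ independent uniform points of $\T_N$, and let $Z_N=\int e^{-\beta H}\,dU_N$. The gas $X^N$ has law $Z_N^{-1}e^{-\beta H}U_N$. Extended periodically, it is a translation invariant process of intensity one. Constants may depend on $d,\beta,w,u$, but not on $N$, which is always taken large.

The \emph{potential} of the gas is the smooth function
\[
\Phi_N(x)=\frac1N\sum_{k\in\Lambda_N}w(k)\widehat{X^N}(k)e^{ik\cdot x},
\]
where $\widehat{X^N}$ is taken over one period. If the configuration is changed by a signed measure $\mu$, then
\begin{equation}
\label{change}
H(X^N+\mu)-H(X^N)=\mu(\Phi_N)+\tfrac12\en_N(\mu)+(\text{change in the short range energy}).
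\end{equation}

\subsection{Multipoles}

For a signed measure $\mu$ on $B_R$ define $Q_\mu\in\Pol_{m-1}$ by $Q_\mu(x)=\sum_{|\alpha|<m}(-1)^{|\alpha|}\mu(y^\alpha)x^\alpha/\alpha!$. The distribution $Q_\mu(\partial)\delta_0$ has Fourier transform $Q_\mu(ik)$, and it has the same moments of degree less than $m$ as $\mu$. By Taylor's formula and (A1), the remainder $r_\mu=\mu-Q_\mu(\partial)\delta_0$ satisfies
\begin{equation}
\label{taylor}
|r_\mu(f)|\le C_R\|\mu\|\sup_{B_R}|\nabla^mf|,\qquad
|\hat r_\mu(k)|\le C_R\|\mu\||k|^m,\qquad
\en_N(r_\mu)+\en(r_\mu)\le C_R\|\mu\|^2 .
\end{equation}
Fix a Euclidean norm $|\cdot|$ on $\Pol_{m-1}$, and consider its subspaces
\[
\Q_0=\{Q:\ Q(0)=0\},\qquad\Q_\fin=\{Q:\ \en(Q(\partial)\delta_0)<\infty\}.
\]
Since $\int w=\infty$, we have $\Q_\fin\subset\Q_0$.

\begin{lemma}
\label{Vw}
We have $1\in V_w\subset\Pol_{m-1}$. For a compactly supported signed measure $\mu$, the following are equivalent: $\en(\mu)<\infty$; $Q_\mu\in\Q_\fin$; $\mu$ annihilates $V_w$.
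\end{lemma}

\begin{proof}
The first two conditions are equivalent by \eqref{taylor}. In particular, every finitely supported measure annihilating $\Pol_{m-1}$ has finite energy, which forces $V_w\subset\Pol_{m-1}$. Every $Q\in\Pol_{m-1}$ equals $Q_\mu$ for some finitely supported $\mu$. So $V_w$ is the annihilator of $\Q_\fin$ for the nondegenerate pairing $(Q,\ph)\mapsto(Q(\partial)\delta_0)(\ph)$, and the remaining claims follow.
\end{proof}

The Riesz gas fits this framework. With $a=(d-s)/2$, take
\[
w(k)=\frac1{\Gamma(a)}\int_1^\infty t^{a-1}e^{-t|k|^2}dt,\qquad
u(x)=\frac1{\Gamma(a)}\int_0^1t^{a-1}(4\pi t)^{-d/2}e^{-|x|^2/4t}dt .
\]
Then $w+\hat u=|k|^{s-d}$, so $H$ differs from the Riesz energy by a constant. We have $w(k)\sim|k|^{s-d}$ at the origin, and (A1) and (A3) hold for $s\le0$. If $\hat\nu$ vanishes to order exactly $j$ at the origin, then $\en(\nu)<\infty$ if and only if $s+2j>0$. In that case $w|\hat\nu|^2\le C|k|^{s+2j-d}e^{-|k|}$, and the Riemann sums converge by dominated convergence. So (A2) holds and $V_w=\Pol_{\lfloor-s/2\rfloor}$. Theorems \ref{riesz-1} and \ref{riesz-2} therefore follow from Theorem \ref{principle} and Lemma \ref{density}(ii); the limits have intensity one by Proposition \ref{apriori}(ii) below.

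\section{An outline of the proof strategy}
\label{outline}

Everything about the gases rests on one observation: a local change of bounded entropy cost cannot lower the energy of a typical configuration by much. We apply it to changes that add prescribed small multipoles at a bounded number of sites. By \eqref{change}, it follows that $\nu(\Phi_N)$ is tight for every such combination $\nu$ of bounded energy, however far apart the sites are.

With one site, this controls the energy of every rearrangement in $D$ that preserves the $V_w$-moments, and tolerance follows. With several distant sites it gives rigidity. Indeed, $X$ and $X'$ are both typical, so the potential of $X'-X$ must also be bounded on these combinations. This is impossible if $X'-X$ has mass zero and infinite energy. The number of points cannot be changed by a small amount, and needs an additional ergodic argument.

Stability under particle moves is the idea behind the Coulomb gap of Efros and Shklovskii \cite{ES}. Long moves of one particle were used to study rigidity in \cite{DV,Th}, and the growth of the potential of an extra charge was used in \cite{DHLM}. Retaining the field along with the points in the limit follows \cite{AM}. The step that reaches the higher moments is the use of moves with exactly prescribed multipoles.

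\section{Estimates for the finite gases}
\label{estimates}

\subsection{A priori bounds}

\begin{proposition}
\label{free}
We have $Z_N\ge e^{-CN}$.
\end{proposition}

The proof is in Section \ref{deferred}. Let $\sigma_N=N^{-2}\sum_{k\in\Lambda_N}\E|\widehat{X^N}(k)|^2\delta_k$. Different Fourier modes are uncorrelated, by translation invariance, so $\operatorname{Var}X^N(f)=\int|\hat f|^2d\sigma_N$ for Schwartz functions $f$.

\begin{proposition}
\label{apriori}
The following hold uniformly in $N$.
\begin{itemize}
\item[\textup{(i)}] For bounded open $B$, the densities of $X^N\cap B$ with respect to $\pi_B$ are uniformly integrable.
\item[\textup{(ii)}] $\E X^N(B_1)^2\le C$, and $\sigma_N$ gives mass at most $C$ to every unit ball.
\item[\textup{(iii)}] $X^N(B_R)\to\infty$ in probability as $R\to\infty$.
\item[\textup{(iv)}] $\E\sup_{B_R}|\nabla^j\Phi_N|^2\le C_{R,j}$ for every $j\ge m$.
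\end{itemize}
\end{proposition}

\begin{proof}
The relative entropy of the gas with respect to $U_N$ is $-\beta\E H-\log Z_N$. Both it and $H$ are nonnegative. So Proposition \ref{free} bounds the entropy and $\E H$ by $CN$. In particular
\begin{equation}
\label{spectral}
\int w\,d\sigma_N=\frac1N\E\,\en_N(X^N)\le C .
\end{equation}

(i) The measure $U_N$ is the Poisson law on $\T_N$ conditioned to have $N$ points, so the entropy with respect to the Poisson law is also at most $CN$. Relative entropy with respect to a product measure is superadditive. By translation invariance, the entropy of the restriction to any fixed cube is bounded, and this gives uniform integrability.

(ii) Choose a Schwartz function $f\ge\one_{B_1}$ whose Fourier transform is supported in a small ball on which $w\ge1$. Then \eqref{spectral} bounds $\E X^N(f)^2$. Next choose $h\in C_c^\infty$ with $|\hat h|\ge1$ on $B_1$. The variance of $X^N(e^{ik_0\cdot x}h)$ is at most $\E X^N(|h|)^2\le C$, and it is at least $\sigma_N(k_0+B_1)$.

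(iii) Take $0\le f\in C_c^\infty(B_1)$ with integral one. The variable $R^{-d}X^N(f(\cdot/R))$ has mean one and variance $\int|\hat f(Rk)|^2d\sigma_N$. The region $|k|<\delta$ contributes at most $C/\inf_{B_\delta}w$, which is small for small $\delta$. The rest tends to zero as $R\to\infty$, by (ii).

(iv) For $|\alpha|\ge m$ we have $\E|\partial^\alpha\Phi_N(x)|^2=\int|k^\alpha|^2w^2d\sigma_N\le C_\alpha$, by (A1) and (ii). Now apply the Sobolev inequality on $B_R$.
\end{proof}

\subsection{Stability under local moves}

\begin{lemma}
\label{short}
Fix $n$ and a bounded open set $B$, and let $z_1+B,\dots,z_n+B$ be disjoint in $\T_N$. Suppose that on some event the points of $X^N$ in $z_j+B$ are replaced by $z_j+\xi_j$, where the laws of the $\xi_j$ on that event are uniformly absolutely continuous with respect to $\pi_B$. Then the number of points removed or added, and the positive part of the change in the short range energy, are tight, uniformly in $N$ and the $z_j$.
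\end{lemma}

\begin{proof}
Except on an event of arbitrarily small probability, each $\xi_j$ has at most $A$ points, and these are at distance at least $\delta$ from each other and from $B^c$. Removing points does not increase the short range energy. By (A3), each new point in $z_j+B$ adds at most
\[
C_{\delta,B}\Big(nA+\sum_{y\in X^N}(1+|y-z_j|)^{-d-1}\Big).
\]
The last sum and the number of removed points have bounded expectations, since $X^N$ has intensity one.
\end{proof}

\begin{proposition}
\label{stable}
Given $n,A$ and $\eps>0$, there are $R$ and $\lambda$ with the following property for all large $N$. Let $z_1,\dots,z_n\in\T_N$ be at mutual distances greater than $2R$, and let
\[
\nu=\sum_{j=1}^nQ_j(\partial)\delta_{z_j},\qquad Q_j\in\Q_0,\quad|Q_j|\le A,\quad\en_N(\nu)\le A .
\]
Then $\P(|\nu(\Phi_N)|>\lambda)\le\eps$.
\end{proposition}

\begin{proof}
Let $K=\dim\Q_0$. By Proposition \ref{apriori}(iii), choose $B=B_R$ with $\P(X^N(B)<K)\le\eps/8n$.

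We first construct a move that adds a given $h\in\Q_0$ to $Q_\xi$. By Lemma \ref{density}(i), the law of $Q_\xi$ under $\pi_B$, restricted to $\{\xi(B)\ge K\}$, has a density $\gamma$. The reference measure here is counting measure for the constant term times Lebesgue measure on $\Q_0$. Set
\[
G_h=\{\xi:\ \xi(B)\ge K,\ \gamma(Q_\xi+h)\ge\gamma(Q_\xi)/2>0\}.
\]
Then $\pi_B(\{\xi(B)\ge K\}\setminus G_h)\le2\|\gamma(\cdot+h)-\gamma\|_{L^1}$, which tends to zero with $h$. For $\xi\in G_h$, let $T_h(\xi,\cdot)$ be the law of a Poisson configuration $\eta$ in $B$ conditioned on $Q_\eta=Q_\xi+h$. Put $T_h(\xi,\cdot)=0$ for other $\xi$. This kernel preserves the number of points. The definition of $G_h$ and a translation of the variable $Q_\xi$ give
\begin{equation}
\label{dominated}
\pi_BT_h\le2\pi_B .
\end{equation}

By Proposition \ref{apriori}(i), we can fix $a\in(0,1)$ such that $\P(X^N\cap B\notin G_h)\le\eps/4n$ whenever $|h|\le aA$. Apply $T_{aQ_j}$ in the ball $z_j+B$, independently for each $j$. All these moves are defined on an event $G$ with $\P(G^c)\le\eps/4$. On $G$, let $X^N+\mu$ be the new configuration and $\Delta H$ the change in energy. The combined kernel $T$ preserves the total number of points, so \eqref{dominated} gives $U_NT\le2^nU_N$. Hence
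\begin{equation}
\label{expmoment}
\E\big[\one_Ge^{-\beta\Delta H}\big]=Z_N^{-1}\int e^{-\beta H}\,d(U_NT)\le2^n .
\end{equation}

By construction $\mu=a\nu+r$, where $r$ is a sum of $n$ remainders as in \eqref{taylor}. The laws of the new configurations in the balls are uniformly absolutely continuous, by \eqref{dominated} and Proposition \ref{apriori}(i), so Lemma \ref{short} applies. By \eqref{taylor} and Proposition \ref{apriori}(iv), both $r(\Phi_N)$ and $\en_N(r)$ are tight. Also $\frac12\en_N(\mu)\le A+\en_N(r)$. Thus \eqref{change} gives, on $G$,
\[
\Delta H\le a\,\nu(\Phi_N)+W,
\]
where $W\ge0$ is tight uniformly in $N$ and $\nu$. By \eqref{expmoment} and Markov's inequality,
\[
\P(\nu(\Phi_N)<-\lambda)\le\eps/4+\P(G,\ W>a\lambda/2)+2^ne^{-\beta a\lambda/2}.
\]
This is at most $\eps/2$ for large $\lambda$. The same argument applies to $-\nu$.
\end{proof}

\begin{corollary}
\label{onesite}
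Fix $R$. The supremum of $|\mu(\Phi_N)|+\en_N(\mu)$, over signed measures $\mu$ on $B_R$ with $\|\mu\|\le1$ that annihilate $V_w$, is tight in $N$.
\end{corollary}

\begin{proof}
Write $\mu=Q_\mu(\partial)\delta_0+r_\mu$, with $Q_\mu\in\Q_\fin$ and $|Q_\mu|\le C_R$. For the first term apply (A2) and Proposition \ref{stable}, with $n=1$, to a basis of $\Q_\fin$. For the second use \eqref{taylor} and Proposition \ref{apriori}(iv).
\end{proof}

\section{Rigidity of the gases}
\label{rigidity}

In this section and the next, $X$ is a thermodynamic limit, and $N\to\infty$ along a sequence for which $X^N\to X$ in law. By Proposition \ref{apriori}(i) and the Dunford--Pettis theorem, the local densities converge weakly in $L^1$. So $X_\inn$ has a density with respect to $\pi_D$, and
\begin{equation}
\label{local}
\E F(X^N)\to\E F(X)\quad\text{for every bounded measurable $F$ depending on a bounded region.}
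\end{equation}
Fix $D$, let $X'$ be as in Section \ref{genset}, and put
\[
\mu=X'-X,\qquad q=\mu(\R^d).
\]
By Lemma \ref{Vw}, to prove $V_w\subset V(X)$ we must show that $\en(\mu)<\infty$ a.s.

\subsection{The potential in the limit}

\begin{proposition}
\label{potential}
Let $\nu$ be a finitely supported distribution annihilating $\Pol_{m-1}$. There is a measurable function $F_\nu$ such that $(X^N,\nu(\Phi_N))\to(X,F_\nu(X))$ in law. Moreover, a.s.
\begin{equation}
\label{cocycle}
F_\nu(X')-F_\nu(X)=\ip\mu\nu .
\end{equation}
\end{proposition}

\begin{proof}
By (A1), the function $w\hat\nu$ extends continuously by zero to the origin and decays rapidly. Choose real $f_n\in C_c^\infty$ with $\sup_k(1+|k|)^{d+1}|\hat f_n-w\hat\nu|\to0$. By Proposition \ref{apriori}(ii),
\[
\sup_N\E\Big|\nu(\Phi_N)-X^N(f_n)+\int f_n\Big|^2=\sup_N\int|w\hat\nu-\hat f_n|^2d\sigma_N\longrightarrow0 .
\]
By Fatou's lemma, $X(f_n)-\int f_n$ is a Cauchy sequence in $L^2$. Let $F_\nu(X)$ be its limit. The joint convergence follows because the approximation is uniform in $N$. Finally, $X'(f_n)-X(f_n)=\mu(f_n)\to\ip\mu\nu$, since $\hat f_n\to w\hat\nu$ in $L^1$.
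\end{proof}

\subsection{Moments of positive degree}

\begin{proposition}
\label{moments}
Almost surely on $\{q=0\}$ we have $\en(\mu)<\infty$. If $\P(q\ne0)>0$, then $\int w|k|^2dk<\infty$.
\end{proposition}

\begin{proof}
For $t>0$ and $Q\in\Q_0$ define
\[
\nu_{t,Q}=\sum_{j=-m}^m(-1)^j\binom{2m}{m+j}Q(\partial)\delta_{jte_1}.
\]
Its Fourier transform is $\chi_t(k)Q(ik)$, where $\chi_t(k)=(2-2\cos tk_1)^m\le4^m$. In particular it annihilates $\Pol_{m-1}$. Put an inner product on $\Q_0$ by
\[
(Q,Q')_t=(Q,Q')+\frac1{(2\pi)^d}\int w(k)\chi_t(k)\,Q(ik)\overline{Q'(ik)}\,dk,
\]
where $(Q,Q')$ is the inner product of the norm $|\cdot|$.

Call a family of random variables \emph{eventually tight} if for each $\eps>0$ there is $\lambda$ such that, for all large $t$, each member exceeds $\lambda$ in modulus with probability at most $\eps$. If $(Q,Q)_t=1$, then $|Q|\le1$ and $\en(\nu_{t,Q})\le4^m$. By (A2) and Propositions \ref{stable} and \ref{potential}, the variables $F_{\nu_{t,Q}}(X)$ with $(Q,Q)_t=1$ are eventually tight. Since $X'$ has the law of $X$, \eqref{cocycle} shows that the variables $\ip\mu{\nu_{t,Q}}$ are eventually tight. The same holds for translates of $\nu_{t,Q}$.

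Let $\rho$ be either $\one_{\{q=0\}}\mu$ or one of the measures $\mu-\delta_{e_i}*\mu$, $1\le i\le d$. Then $Q_\rho\in\Q_0$, and the variables $\ip\rho{\nu_{t,Q}}$ are eventually tight. By \eqref{taylor} and (A1),
\[
\big|\ip\rho{\nu_{t,Q}}-(Q_\rho,Q)_t\big|\le C_D\|\rho\||Q|,
\]
with $C_D$ independent of $t$. Let $Q$ run over an orthonormal basis for $(\cdot,\cdot)_t$ and sum the squares. It follows that $(Q_\rho,Q_\rho)_t$ is eventually tight.

On the other hand, the Riemann--Lebesgue lemma on $\{|k|>\delta\}$, followed by $\delta\to0$, gives
\[
\liminf_{t\to\infty}(Q,Q)_t\ge\binom{2m}m\en(Q(\partial)\delta_0)\qquad\text{for every }Q\in\Q_0 .
\]
Hence $Q_\rho\in\Q_\fin$ a.s., that is, $\en(\rho)<\infty$. The first choice of $\rho$ gives the first claim. The others give $\int w|\hat\mu|^2|1-e^{-ik_i}|^2dk<\infty$ for each $i$. If $q\ne0$, then $|\hat\mu|$ is bounded below near the origin, and the second claim follows.
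\end{proof}

\subsection{The number of points}

The next proposition completes the proof that $V_w\subset V(X)$.

\begin{proposition}
\label{number}
We have $q=0$ a.s.
\end{proposition}

\begin{proof}
By Proposition \ref{moments} we may assume $\int w|k|^2dk<\infty$. Then $\Q_\fin=\Q_0$ and $V_w=\Pol_0$. Define
\[
g(x)=\tfrac12\en(\delta_x-\delta_0)=\frac1{(2\pi)^d}\int w(k)(1-\cos k\cdot x)\,dk .
\]
By the Riemann--Lebesgue lemma, $g(x)\to\infty$ and $\nabla^2g(x)\to0$ as $|x|\to\infty$; the first statement uses $\int w=\infty$. Hence $\nabla g(x)=o(|x|)$. Since $\sqrt g$ is even and subadditive, $g(x+y)/g(x)\to1$ as $|x|\to\infty$ for each $y$.

By Proposition \ref{stable} with $n=1$ and Proposition \ref{apriori}(iv), the functions $\Phi_N-\Phi_N(0)$ are tight in $C^\infty(\R^d)$. Along a subsequence they converge, jointly with $X^N$, to a function $\Phi$. The pair $(X,\nabla\Phi)$ is translation invariant, and $\nu(\Phi)=F_\nu(X)$ a.s.\ for $\nu$ as in Proposition \ref{potential}. Set
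\[
Y_t=\frac{2\Phi(0)-\Phi(te_1)-\Phi(-te_1)}{2g(te_1)} .
\]

\emph{Step 1: $\P(|Y_t|>3)\to0$ as $t\to\infty$.}
Choose $B=B_R$ such that $G=\{X^N(B)\ge1\}$ has probability at least $1-\eps$, and let $B'=te_1+B$ with $t>2R$. On $G$, move a uniformly chosen point $x\in X^N\cap B$ to an independent uniform position $y\in B'$. By the Mecke formula for the Poisson process, the image of $U_N$ under this kernel has density $\xi\mapsto\xi(B')/(\xi(B)+1)$ with respect to $U_N$. As in \eqref{expmoment}, $\E[\one_Ge^{-\beta\Delta H}]\le\E X^N(B')=|B|$.

The point $y$ is at distance at least $\delta$ from $X^N$ with probability at least $1-C\delta^d$. So the increase in the short range energy is bounded above in probability, as in Lemma \ref{short}. Corollary \ref{onesite} applies to $\delta_x-\delta_0$ and, after a translation, to $\delta_y-\delta_{te_1}$. Hence \eqref{change} gives
\[
\Delta H\le\Phi_N(te_1)-\Phi_N(0)+\en_N(\delta_{te_1}-\delta_0)+W,
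\]
with $W$ tight uniformly in $N$ and $t$. By (A2), the energy term tends to $2g(te_1)$. Letting $N\to\infty$, then $t\to\infty$, and then $\eps\to0$, we obtain $\P(\Phi(te_1)-\Phi(0)<-3g(te_1))\to0$. Exchanging $B$ and $B'$ gives the matching upper bound. Translation invariance gives the same bounds for $\Phi(-te_1)-\Phi(0)$.

\emph{Step 2: resampling shifts $Y_t$ by $q$.}
Given $(X,X')$, draw $\Phi$ and $\Phi'$ independently from the conditional laws of the potential given $X$ and given $X'$. Define $Y'_t$ from $\Phi'$. Apply \eqref{cocycle} to $\nu=\partial^\alpha\delta_x$, with $|\alpha|=m$ and $x$ rational. It shows that $P=\Phi'-\Phi+g*\mu$ is a.s.\ a polynomial. The laws of $\nabla\Phi(x)$ and $\nabla\Phi'(x)$ do not depend on $x$, so $\nabla P(x)/|x|\to0$ in probability as $|x|\to\infty$. Thus $\nabla P$ is a.s.\ constant along every rational ray from the origin, and $P$ is affine. Consequently, a.s.
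\[
Y'_t-Y_t=\frac{g*\mu(te_1)+g*\mu(-te_1)-2g*\mu(0)}{2g(te_1)}\longrightarrow q .
\]

\emph{Step 3: $Y_t$ is asymptotically uncorrelated with $q$.}
Let $S=X(D)-\E[X(D)\mid X_\out]$, which is in $L^2$, and let $\tau_x$ denote translation. A translation invariant event of $X$ can be approximated by local events, and these can be translated away from $D$. So such an event belongs to $\sigma(X_\out)$ up to a null set. By the mean ergodic theorem, the average $S_R$ of $S\circ\tau_x$ over $x\in B_R$ tends to $0$ in $L^2$.

For fixed $x$, the difference $Y_t\circ\tau_x-Y_t$ is a combination of three increments of $\Phi$ along the vector $x$, divided by $g(te_1)$. It therefore tends to zero in probability. Put $\theta=\arctan$. By translation invariance and dominated convergence, $\E[S\,\theta(Y_t)]=\E[S_R\,\theta(Y_t)]+o(1)$ as $t\to\infty$, for each $R$. Hence $\E[S\,\theta(Y_t)]\to0$.

The pairs $(X,\Phi)$ and $(X',\Phi')$ are conditionally independent and identically distributed given $X_\out$. Therefore
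\[
\E\big[q\,(\theta(Y'_t)-\theta(Y_t))\big]=2\,\E[S\,\theta(Y_t)]\longrightarrow0 .
\]
By Step 2, the left side is $\E[q\,(\theta(Y_t+q)-\theta(Y_t))]+o(1)$. The last integrand is nonnegative, and it is at least $\theta(4)-\theta(3)$ when $q\ne0$ and $|Y_t|\le3$. Step 1 now gives $\P(q\ne0)=0$.
\end{proof}

\section{Tolerance of the gases}
\label{tolerance}

\begin{proof}[\textbf{Proof of Theorem \ref{principle}}]
By Section \ref{rigidity} and Lemma \ref{criterion}, it remains to show that $X$ and $X^*$ have equivalent laws, for $V=V_w$.

Resample $X^N$ inside $D$ according to $\kappa_V$, and call the result $X^{N*}$. The density of $X^{N*}_\inn$ with respect to $\pi_D$ is a conditional expectation of the density of $X^N_\inn$. So these densities are uniformly integrable, and Lemma \ref{short} applies. The measure $X^{N*}-X^N$ annihilates $V_w$. By \eqref{change} and Corollary \ref{onesite}, for every $\eps>0$ there is $\lambda$ such that
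\[
\P\big(H(X^{N*})-H(X^N)>\lambda\big)\le\eps\qquad\text{for all large }N .
\]

Let $J$ be the joint law of a sample $\xi$ from $U_N$ and its resampled version $\xi^*$. It is symmetric, because $\xi$ and $\xi^*$ are conditionally independent and identically distributed given the outside and the $V$-moments of the inside. The pair $(X^N,X^{N*})$ has law $Z_N^{-1}e^{-\beta H(\xi)}J$, and the reversed pair has law $Z_N^{-1}e^{-\beta H(\xi^*)}J$. On $\{H(\xi^*)-H(\xi)\le\lambda\}$ the first law is at most $e^{\beta\lambda}$ times the second. Applying this to each coordinate gives, for every event $E$,
\[
\P(X^N\in E)\le\eps+e^{\beta\lambda}\P(X^{N*}\in E),\qquad
\P(X^{N*}\in E)\le\eps+e^{\beta\lambda}\P(X^N\in E).
\]
If $E$ depends on a bounded region, each of these probabilities is the expectation of a fixed bounded local function of $X^N$. By \eqref{local}, both inequalities hold for $X$ and $X^*$. They extend to all events by the monotone class theorem. Since $\eps$ is arbitrary, $X$ and $X^*$ have the same null sets.
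\end{proof}

\section{Classification of conservation laws}
\label{classification}

We now prove Theorem \ref{class}. The space $V(X)$ is closed under locally uniform limits, and it is isometry invariant if $X$ is. Such spaces are familiar from the Pompeiu problem, and the next proposition is related to the spectral synthesis theorem of Brown, Schreiber and Taylor \cite{BST}. We give a direct proof.

\begin{proposition}
\label{finite}
Let $d\ge2$, and let $V\subset C(\R^d)$ be a closed isometry invariant subspace annihilated by a nonzero finitely supported signed measure $\mu$. Then $V\subset\Pol_r$ for some $r$.
\end{proposition}

\begin{proof}
By mollification, $V^\infty=V\cap C^\infty$ is dense in $V$. It is stable under partial derivatives and under $(Ax)\cdot\nabla$ for real antisymmetric $A$, since these are limits of difference quotients along isometries. Represent a finitely supported complex distribution $T$ by the exponential polynomial $k\mapsto T(e^{k\cdot x})$. Let $\mathcal I$ be the set of exponential polynomials that represent distributions annihilating $V^\infty$. It is a linear space, stable under multiplication by polynomials and by $e^{k\cdot y}$, $y\in\R^d$. It is also stable under orthogonal changes of variable and under the operators $L_A=(Ak)\cdot\nabla_k$.

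Fix $\zeta\in\C^d\setminus\{0\}$. Call a polynomial \emph{good} if its homogeneous part of highest degree does not vanish at $\zeta$. We claim that $\mathcal I$ contains a good polynomial.

Let $y_1,y_2,\dots$ be the atoms of $\mu$. As $d\ge2$, we can rotate $\mu$ so that no difference $y_i-y_j$, $i\ne j$, is a complex multiple of $\zeta$. Then each linear form $A\mapsto(A\zeta)\cdot(y_i-y_j)$ is nonzero, and we fix an antisymmetric $A$ at which none of them vanishes. Suppose that $\mathcal I$ contains $F=\sum_{j=1}^nP_j(k)e^{k\cdot y_j}$ with all $P_j$ good. The measure $\mu$ supplies such an $F$ to begin with. If $n\ge2$, put $G=e^{-k\cdot y_n}F$. Then $\mathcal I$ also contains
\[
e^{k\cdot y_n}\big(P_nL_AG-(L_AP_n)G\big)=\sum_{j<n}\Big((Ak)\cdot(y_j-y_n)\,P_nP_j+P_nL_AP_j-P_jL_AP_n\Big)e^{k\cdot y_j}.
\]
Since $L_A$ does not raise degrees, all the new coefficients are good. By induction we reach $n=1$, which proves the claim.

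Let $I$ be the ideal of polynomials in $\mathcal I$. By the claim, the highest degree parts of its elements have no common zero other than the origin. By the Nullstellensatz, the ideal they generate contains all monomials of some degree $r_0$. Lowering degrees repeatedly, we see that every polynomial is congruent modulo $I$ to one of degree less than $r_0$. So $I$ has finite codimension, and its zero set in $\C^d$ is finite. That set is rotation invariant, and every nonzero vector has an infinite orbit, so it is contained in $\{0\}$. By the Nullstellensatz again, $I$ contains all monomials of some degree $r+1$. Thus $V^\infty\subset\Pol_r$, and so $V\subset\Pol_r$.
\end{proof}

\begin{proposition}
\label{list}
For $d\ge2$, the finite dimensional isometry invariant spaces of polynomials are exactly the spaces $V_\ell$, and these are distinct.
\end{proposition}

\begin{proof}
Let $\mathcal H_l$ be the space of homogeneous harmonic polynomials of degree $l$. These are absolutely irreducible and pairwise non-isomorphic representations of $O(d)$, and the space of all polynomials is $\bigoplus_l\mathcal H_l\otimes\R[|x|^2]$. So an $O(d)$ invariant subspace has the form $V=\bigoplus_l\mathcal H_l\otimes W_l$. It is translation invariant if and only if it is stable under partial derivatives.

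In that case $V$ is stable under the Laplacian. For $h\in\mathcal H_l$ we have
\[
\Delta(|x|^{2j}h)=2j(2j+2l+d-2)|x|^{2j-2}h .
\]
So the Laplacian lowers the degree in $|x|^2$ by exactly one, and $W_l$ is spanned by an initial segment of $1,|x|^2,|x|^4,\dots$. Hence $V$ is the sum of the blocks $|x|^{2j}\mathcal H_l$ over a finite set $\Sigma$ of pairs $(j,l)$.

Put $c_l=1/(2l+d-2)$ for $l\ge1$, and $c_0=0$. For $0\ne h\in\mathcal H_l$, the polynomial $h_a=x_ah-c_l|x|^2\partial_ah$ lies in $\mathcal H_{l+1}$, and
\[
\partial_a(|x|^{2j}h)=2j|x|^{2j-2}h_a+(1+2jc_l)|x|^{2j}\partial_ah .
\]
The $h_a$ are not all zero, since $\sum_ax_ah_a=(1-lc_l)|x|^2h\ne0$. The $\partial_ah$ are not all zero if $l\ge1$. So a sum of blocks is translation invariant if and only if $\Sigma$ is stable under $(j,l)\mapsto(j,l-1)$ for $l\ge1$ and under $(j,l)\mapsto(j-1,l+1)$ for $j\ge1$. The first condition says that $\Sigma=\{(j,l):l<\ell_j\}$ for some numbers $\ell_j$. The second says that $\ell_{j-1}>\ell_j$ whenever $j\ge1$ and $\ell_j>0$.
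\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{class}}]
If $X$ is not maximally rigid, then for some $D$ the finitely supported measure $X'-X$ is nonzero with positive probability. Almost surely it annihilates a countable dense subset of $V(X)$, and hence all of $V(X)$. Apply Propositions \ref{finite} and \ref{list}.
\end{proof}

\section{Construction of a process of each type}
\label{construction}

We prove Theorem \ref{realize}. The Poisson process settles $\ell=\emptyset$, so let $V=V_\ell\ne\{0\}$, with basis $\ph=(\ph_1,\dots,\ph_K)$. We add to a Poisson process sparse, tiny clusters whose shapes record the $V$-moments of large balls. Bj\"orklund \cite{Bj} uses marker simplices to encode an entire configuration. Here the markers must reveal the $V$-moments and impose no other constraint.

\subsection{The process}

Call a set of $d+1$ points \emph{scalene} if it is affinely independent and its mutual distances are distinct. As $d\ge2$, only the identity isometry preserves such a set. In each congruence class choose, in a Borel way, a representative containing the origin, and call it a \emph{shape}. Every scalene set is then $g\sigma$ for a unique isometry $g$ and shape $\sigma$. By invariance, Lebesgue measure on $(d+1)$-point sets is the product of Haar measure $dg$ and a non-atomic measure $\lambda$ on shapes. We normalize $dg$ so that its image under $g\mapsto g(0)$ is Lebesgue measure.

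Let $X_0$ be a unit Poisson process, and put $R_j=2^j$. For $j\ge1$, let $\Gamma_j$ be independent Poisson processes of isometries with intensities $jR_j^{-d}\,dg$. Suppose that $X_{j-1}$ has been defined. Starting from $\eps_0=1$, choose $0<\eps_j\le\eps_{j-1}/4$ so small that
\begin{equation}
\label{close}
\P\big(X_{j-1}\text{ has two points in }B_{4R_j}\text{ at distance at most }\eps_j\big)\le2^{-j}.
\end{equation}
Let $\Sh_j$ be the set of shapes with diameter in $(\eps_j/2,\eps_j]$. Split it into Borel sets $\Sh_{j,a}$, $a\in\Z^K$, of positive measure. For each $a$ choose a probability measure $\lambda_{j,a}$, equivalent to the restriction of $\lambda$ to $\Sh_j$, with $\lambda_{j,a}(\Sh_{j,a})\ge1-2^{-j}$.

For $g\in\Gamma_j$ define, taking integer parts in each coordinate,
\[
a(g)=\Big\lfloor2^{j^2}\sum_{x\in X_{j-1}\cap gB_{R_j}}\ph(g^{-1}x)\Big\rfloor .
\]
Draw shapes $\sigma_g$ from $\lambda_{j,a(g)}$, conditionally independently. We call $g\sigma_g$ a \emph{cluster of level $j$} with \emph{anchor} $g(0)$. Let $X_j$ be the union of $X_{j-1}$ and these clusters, and let $X=\bigcup_jX_j$.

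Since $\sum_jjR_j^{-d}<\infty$, the process $X$ has finite intensity. Its law is isometry invariant. It is a translation equivariant function of an independently marked Poisson process, so it is mixing. From now on fix a bounded open set $D\subset B_\rho$, and put $B=B_{\rho+1}$.

\subsection{Rigidity}

By the Borel--Cantelli lemma, a.s.\ the following hold for all large $j$.
\begin{enumerate}
\item No cluster of level at least $j$ has its anchor in $B$.
\item Some $g\in\Gamma_j$ has $|g(0)|<R_j/2$.
\item Every such $g$ has $\sigma_g\in\Sh_{j,a(g)}$.
\item Any two points of $X\cap B_{4R_j}$ at distance at most $\eps_j$ belong to one cluster of level at least $j$.
\end{enumerate}
Indeed, $B$ contains finitely many anchors in all, and statements 2 and 3 fail with probabilities at most $e^{-cj}$ and $Cj2^{-j}$. The anchors of level at least $j$ form a Poisson process of bounded intensity, independent of $X_{j-1}$. If statement 4 fails and the event in \eqref{close} does not occur, then one of these anchors lies in $B_{5R_j}$ within distance $3\eps_j$ of another one or of a point of $X_{j-1}$. This has probability at most $C(R_j\eps_j)^d\le C2^{-j}$.

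Take such a $j$, with $R_j>2\rho$. By statements 1 and 4, the clusters of level at least $j$ that meet $B_{3R_j}$ can be recognized from $X_\out$: they are the groups of points at mutual distances at most $\eps_j$. Removing them gives $X_{j-1}\cap B_{3R_j}\setminus D$. The clusters of level $j$ are identified by their diameters, and each reveals its $g$ and $\sigma_g$. By statements 2 and 3, we thus learn $g$ and $a(g)$ for some $g$ with $D\subset gB_{R_j}\subset B_{3R_j}$.

Subtracting the known contribution of the points outside $D$, we obtain $X_\inn(\ph\circ g^{-1})$ with an error at most $2^{-j^2}$ in each coordinate. Since $V$ is invariant, $\ph=A_g(\ph\circ g^{-1})$ for a matrix $A_g$, whose norm is bounded by a fixed polynomial in $R_j$. So $X_\out$ determines $X_\inn(\ph)$ up to an error $C2^{Cj-j^2}$. Letting $j\to\infty$ shows that $V\subset V(X)$.

\subsection{Tolerance}

\begin{lemma}
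\label{level}
For each $j$, the law of $X_j$ is equivalent to a law under which the inside has distribution $\pi_D$ and is independent of the outside.
\end{lemma}

\begin{proof}
Call the points of $X_0$ and the clusters of level at most $j$ \emph{pieces}. Modify the construction as follows: if $g\in\Gamma_i$ with $i\le j$ and $|g(0)|\le\rho+1+R_j$, draw $\sigma_g$ from $\lambda_{i,0}$ instead of $\lambda_{i,a(g)}$. This concerns finitely many $g$, and the two measures are equivalent. So the law of the family of pieces is replaced by an equivalent law.

In the modified construction no shape depends on the points in $B$. The pieces contained in $B$ form a Poisson process of pieces, independent of all the other pieces. The other pieces miss $D$, because they have diameter less than one. Let $\xi$ be the union of the pieces contained in $B$. Its law is absolutely continuous with respect to $\pi_B$, because clusters have absolutely continuous intensities. It also dominates a positive multiple of $\pi_B$, because with positive probability $B$ contains no cluster. So we may replace $\xi$ by an independent Poisson process on $B$ without changing the null sets. The resulting law has the stated form.
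\end{proof}

Resampling by $\kappa_V$ preserves equivalence of laws, and it fixes the product law in Lemma \ref{level}. Hence $X_j$ and $X_j^*$ have equivalent laws.

Write $X=\Psi(X_j,\omega)$, where $\omega$ is the independent randomness used at levels above $j$. Let $E_j$ be the event that, for all $i>j$ and $g\in\Gamma_i$, the anchor $g(0)$ is outside $B$ and the ball $gB_{R_i}$ either contains $B$ or misses it. This event depends only on $\omega$, and $\P(E_j^c)\le C\sum_{i>j}i/R_i\to0$.

On $E_j$ the clusters above level $j$ lie outside $D$. By induction on the level, and because $V$ is isometry invariant, they depend on $X_j$ only through $(X_j)_\out$ and $M_V((X_j)_\inn)$. Resampling changes neither of these. Therefore
\[
\P(X\in\cdot\,,E_j)=\P(\Psi(X_j,\omega)\in\cdot\,,E_j)\quad\text{and}\quad\P(X^*\in\cdot\,,E_j)=\P(\Psi(X^*_j,\omega)\in\cdot\,,E_j)
\]
are equivalent measures. Also $X_\inn=(X_j)_\inn$ on $E_j$. Letting $j\to\infty$, we see that $X_\inn$ has a density with respect to $\pi_D$, and that $X$ and $X^*$ have equivalent laws. By Lemma \ref{criterion}, $X$ is of type $V$.

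If $V(X)$ were larger than $V$, then by Theorem \ref{class} it would contain a polynomial outside $V$. This is excluded by Lemma \ref{density}(ii), and Theorem \ref{realize} is proved. \qed

\section{Proof of Proposition \ref{free}}
\label{deferred}

We need a set of configurations of probability at least $e^{-CN}$ on which the energy is of order $N$. Matching moments cell by cell is a standard way to suppress long wavelengths \cite{GJT,LK}, but exact matching has probability zero. We allow small errors and integrate over them. The first lemma is a nondegenerate form of the existence of averaging sets \cite{SZ}.

Let $\ph=(\ph_1,\dots,\ph_K)$ be a basis of the polynomials in $\Pol_{m-1}$ with integral zero over the unit cube.

\begin{lemma}
\label{design}
There is $n_0$ such that for each $n\ge n_0$ there are $c,\delta>0$ with the following property. Let $x_1,\dots,x_n$ be independent uniform points in the unit cube. Let $G$ be the event that they are at distance at least $\delta$ from each other and from the boundary. Then
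\[
\P\Big(G,\ \sum_i\ph(x_i)\in A\Big)\ge c|A|\qquad\text{for all Borel }A\subset[-\delta,\delta]^K .
\]
\end{lemma}

\begin{proof}
For each $n$ choose distinct interior points $z_1,\dots,z_n$, so that they become equidistributed as $n\to\infty$. Put $b(x)=\prod_jx_j(1-x_j)$ and $T_a(x)=x+b(x)\nabla(a\cdot\ph)(x)$ for $a\in\R^K$. For small $a$, this map sends the open cube injectively into itself. The maps $F_n(a)=n^{-1}\sum_i\ph(T_az_i)$ converge in $C^1$ near the origin to $F(a)=\int\ph(T_ax)\,dx$. We have $F(0)=0$, and $F'(0)$ is the positive definite matrix $(\int b\,\nabla\ph_i\cdot\nabla\ph_j)_{i,j}$. Hence, for large $n$, the map $F_n$ has a nondegenerate zero near the origin. So $(x_i)\mapsto\sum_i\ph(x_i)$ vanishes, and is a submersion, at some tuple of distinct interior points. The claim follows from the local form of a submersion.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{free}}]
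Divide $[0,L)^d$ into boxes of integer volume with all sides in $[n_0,3n_0]$. This can be done by repeated cutting. If a box of integer volume has all sides at least $n_0$ and one side longer than $3n_0$, then the cuts across that side which give integer volumes are at most one apart, and one of them leaves both parts with sides at least $n_0$.

Under $U_N$, the probability that each box $B$ contains exactly $|B|$ points is at least $N!/N^N\ge e^{-N}$. Condition on this event. Let $e_B\in\R^K$ be the sum of $\ph$ over the points of $B$, after mapping $B$ affinely onto the unit cube. Put $e=(e_B)\in\R^M$, where $M\le KN$. Only finitely many values of $|B|$ occur, so Lemma \ref{design} holds in all boxes with the same $c$ and $\delta$.

Suppose that the event $G$ occurs in every box and that $e\in[-\delta,\delta]^M$. The points are then uniformly separated, so the short range energy is at most $CN$. In each box, write the counting measure minus Lebesgue measure as $\theta_B+r_B$, where $\theta_B$ has a density in $\Pol_{m-1}$ on $B$ and $r_B$ annihilates $\Pol_{m-1}$. Then $\theta_B$ is linear in $e_B$, with $\|\theta_B\|_{L^2}\le C|e_B|$, and $\|r_B\|\le C$. Put $\theta=\sum\theta_B$ and $r=\sum r_B$. Lebesgue measure on the torus has no nonzero Fourier modes, so the first term of $H$ is at most $\en_N(\theta)+\en_N(r)$.

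Let $f(x)=N^{-1}\sum_{k\in\Lambda_N}w(k)\hat r(k)e^{ik\cdot x}$. Taylor's formula, the Sobolev inequality in each box, and the boundedness of $w(k)|k|^{2m}(1+|k|)^{2d}$ give
\[
\en_N(r)=r(f)\le C\sum_B\sup_B|\nabla^mf|\le C\sqrt N\,\|\nabla^mf\|_{H^d(\T_N)}\le C\sqrt{N\en_N(r)} .
\]
Thus $\en_N(r)\le CN$. Write $\en_N(\theta)=e\cdot Se$, with $S$ a positive semidefinite matrix. We have shown that
\[
Z_N\ge e^{-CN}\int_{[-\delta,\delta]^M}\exp\big(-\tfrac12|e|^2-\beta\,e\cdot Se\big)\,de
=e^{-CN}\,\frac{(2\pi)^{M/2}\,\P(\zeta\in[-\delta,\delta]^M)}{\det(I+2\beta S)^{1/2}},
\]
where $\zeta$ is a centred Gaussian vector with covariance $(I+2\beta S)^{-1}$.

\v{S}id\'ak's inequality \cite{Si} states that $\P(|\zeta_i|\le\delta\text{ for all }i)\ge\prod_i\P(|\zeta_i|\le\delta)$ for any centred Gaussian vector. Each $\zeta_i$ has variance at most one, so this probability is at least $e^{-CN}$.

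The form $\en_N$ on $L^2(\T_N)$ has eigenvalues $w(k)$, $k\in\Lambda_N$, and zero. Since $\|\theta\|_{L^2}\le C|e|$, the min-max principle gives
\[
\log\det(I+2\beta S)\le\sum_{k\in\Lambda_N}\log(1+Cw(k))\le CN .
\]
The last step holds because, by (A1), the summand is bounded by a radial, decreasing, integrable function. Hence $Z_N\ge e^{-CN}$.
\end{proof}

\begin{thebibliography}{DHLM}

\bibitem[AM]{AM} M. Aizenman and P. A. Martin, Structure of Gibbs states of one dimensional Coulomb systems, \emph{Comm. Math. Phys.} 78 (1980), 99--116.

\bibitem[Bj]{Bj} M. Bj\"orklund, Hyperuniform Delone realizations and rigidity, arXiv:2608.16547.

\bibitem[BST]{BST} L. Brown, B. M. Schreiber and B. A. Taylor, Spectral synthesis and the Pompeiu problem, \emph{Ann. Inst. Fourier} 23 (1973), 125--154.

\bibitem[CN]{CN} R. Chhaibi and J. Najnudel, Rigidity of the $\mathrm{Sine}_\beta$ process, \emph{Electron. Commun. Probab.} 23 (2018).

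\bibitem[DHLM]{DHLM} D. Dereudre, A. Hardy, T. Lebl\'e and M. Ma\"ida, DLR equations and rigidity for the Sine-beta process, \emph{Comm. Pure Appl. Math.} 74 (2021), 172--222.

\bibitem[DV]{DV} D. Dereudre and T. Vasseur, Number-rigidity and $\beta$-circular Riesz gas, \emph{Ann. Probab.} 51 (2023).

\bibitem[ES]{ES} A. L. Efros and B. I. Shklovskii, Coulomb gap and low temperature conductivity of disordered systems, \emph{J. Phys. C} 8 (1975), L49--L51.

\bibitem[GJT]{GJT} A. Gabrielli, M. Joyce and S. Torquato, Tilings of space and superhomogeneous point processes, \emph{Phys. Rev. E} 77 (2008), 031125.

\bibitem[GGT]{GGT} U. Gangopadhyay, S. Ghosh and K. A. Tan, Approximate Gibbsian structure in strongly correlated point fields and generalized Gaussian zero ensembles, arXiv:2211.01940.

\bibitem[GK]{GK} S. Ghosh and M. Krishnapur, Rigidity hierarchy in random point fields: random polynomials and determinantal processes, arXiv:1510.08814.

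\bibitem[GP]{GP} S. Ghosh and Y. Peres, Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues, \emph{Duke Math. J.} 166 (2017), 1789--1858.

\bibitem[LR]{LR} R. Lachi\`eze-Rey, Rigidity of random stationary measures and applications to point processes, arXiv:2409.18519.

\bibitem[Le]{Le} T. Lebl\'e, DLR equations, number-rigidity and translation-invariance for infinite-volume limit points of the 2DOCP, arXiv:2410.04958.

\bibitem[Lew]{Lew} M. Lewin, Coulomb and Riesz gases: the known and the unknown, \emph{J. Math. Phys.} 63 (2022), 061101.

\bibitem[LK]{LK} L. Lotz and M. A. Klatt, Persistence of asymptotic variance under transport: from hyperfluctuation to stealthy hyperuniformity, arXiv:2605.22803.

\bibitem[Pei]{Pei} Y. R. Pei, Uniform displacement bounds and Gibbs limits for periodic one-dimensional Riesz gases, arXiv:2609.28503.

\bibitem[SZ]{SZ} P. D. Seymour and T. Zaslavsky, Averaging sets: a generalization of mean values and spherical designs, \emph{Adv. Math.} 52 (1984), 213--240.

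\bibitem[Si]{Si} Z. \v{S}id\'ak, Rectangular confidence regions for the means of multivariate normal distributions, \emph{J. Amer. Statist. Assoc.} 62 (1967), 626--633.

\bibitem[Th]{Th} E. Thoma, Non-rigidity properties of the Coulomb gas, arXiv:2303.11486.

\end{thebibliography}
\end{document}
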